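\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
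\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qp}{\QQ_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bC}{\mathsf{C}}
\newcommand{\bL}{\mathsf{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rT}{\mathrm{T}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Supersingular Iwasawa theory for elliptic curves over totally real fields}
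\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kato divisibility in the plus and minus Iwasawa main conjectures for modular elliptic curves over totally real fields of arbitrary degree, under explicit hypotheses. The reduction above $p$ may be supersingular at any primes of degree one. The divisibility is integral, and it holds equivariantly over abelian $p$-extensions.

No cyclotomic Euler system is used. We apply the theory of Heegner points over cyclic extensions of the base field, and separate the resulting product of $L$-values by means of the trivial zeros which appear in families of tamely ramified characters. As an application, we bound Selmer ranks in the cyclotomic tower by orders of vanishing of signed $p$-adic $L$-functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

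\subsection{The setting}

Let $F$ be a totally real field of degree $d$, and $E/F$ a modular elliptic curve of conductor $\fn$. Let $p\ge5$ be a prime, unramified in $F$ and coprime to $\fn$. We suppose that \emph{every prime above $p$ at which $E$ is supersingular has residue degree one}. Let $F_\infty/F$ be the cyclotomic $\Zp$-extension, $\Gamma$ its Galois group, and $\Lambda=\Zp[[\Gamma]]$.

Following Kobayashi \cite{Kob}, one attaches to $E$ two Selmer groups over $F_\infty$, with Pontryagin duals $X^\pm(E/F_\infty)$. Following Pollack \cite{Pol}, one defines two elements $L_p^\pm(E)\in\Lambda$, which interpolate $L(E,\chi,1)$ at the characters $\chi$ of order $p^m$ with $(-1)^m=\pm1$. The definitions are given in \S\ref{s:L} and \S\ref{s:Sel}. If all the primes above $p$ are ordinary, both signs give the classical objects.

\begin{conjecture}[Signed main conjecture]\label{conj}
The module $X^\pm(E/F_\infty)$ is torsion and, for a suitable period, its characteristic ideal is generated by $L_p^\pm(E)$.
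\end{conjecture}

For $F=\QQ$, the divisibility of $L_p^\pm(E)$ by the characteristic ideal comes from Kato's Euler system \cite{Kat,Kob}, and the equality is known in many cases \cite{BSTW,CLW}. For real quadratic $F$ and split ordinary $p$, Loeffler and Zerbes \cite{LZ} proved this ``Kato divisibility'' with an Euler system for $\mathrm{GSp}_4$. Their construction passes through Hida families and is special to $d=2$. Wan's results in the opposite direction \cite{Wan} also require ordinary reduction. We know of no earlier case of the Kato divisibility at a supersingular prime, apart from those which reduce to elliptic modular forms or to Hecke characters, and those in which the Selmer group is trivial.

\subsection{Results}

We make the following hypotheses.
\begin{enumerate}[(H1)]
\item Either $d$ is even, or $E$ has a prime of multiplicative reduction.
\item The representation $\rho:G_F\to\GL_2(\Zp)$ on $T_pE$ is surjective.
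\item For $\fp\mid p$, the reduction of $E$ at $\fp$ has no rational point of order $p$. For $v\mid\fn$, the curve $E$ has no point of order $p$ over the unramified quadratic extension of $F_v$.
\item The newform of $E$ is the only Hilbert newform of parallel weight $2$, trivial character and level dividing $\fn$ whose mod $p$ representation is $E[p]$.
\end{enumerate}
The first half of (H3) is automatic at supersingular primes. If $E$ has no complex multiplication, then (H2), (H4) and the second half of (H3) exclude only finitely many $p$.

\begin{lettertheorem}\label{A}
Assume (H1)--(H4), and let $s\in\{+,-\}$. If $L_p^s(E)\ne0$, then $X^s(E/F_\infty)$ is a torsion $\Lambda$-module, and its characteristic ideal divides $L_p^s(E)$ in $\Lambda$.
\end{lettertheorem}

There is no condition on the rank or the root number of $E$. One may use any period for which the Mazur--Tate elements of $E$ are $p$-integral; the period defined by compactly supported integral Betti cohomology is an example.

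Theorem \ref{A} is a specialisation of an equivariant statement. This also holds over the CM extensions $K/F$ called \emph{admissible} in \S\ref{ss:conv}, where it involves at least $d+1$ variables.

\begin{lettertheorem}[Theorems \ref{thm:K} and \ref{thm:F}]\label{B}
Assume (H1)--(H4). Let $\cF$ be $F$ or an admissible CM extension $K$. Let $S$ be a finite set of primes of $\cF$ not dividing $p\fn$, split over $F$ if $\cF=K$. Let $G_S$ be the Galois group of the maximal abelian pro-$p$ extension of $\cF$ unramified outside $S$ and $p$. Then, for either sign, the signed $p$-adic $L$-function $\cL_S\in\Zp[[G_S]]$ lies in the Fitting ideal of $H^2$ of the signed Selmer complex.
\end{lettertheorem}

We deduce cases of the Bloch--Kato conjecture, and one inequality in the $p$-adic Birch--Swinnerton-Dyer conjecture.

\begin{lettertheorem}\label{C}
Assume (H1)--(H4). Let $\chi$ be a character of $\Gamma$ of order $p^m$, and $s=(-1)^m$; if $m=0$, either sign is allowed. Then
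\[ \dim H^1_{\mathrm f}(F,V_pE\otimes\chi)\le\ord_\chi L_p^s(E). \]
In particular, $\operatorname{rank}E(F)\le\ord_{\mathbf 1}L_p^\pm(E)$; and if $\chi\neq1$ and $L(E,\chi,1)\ne0$, then $H^1_{\mathrm f}(F,V_pE\otimes\chi)=0$. If both $L_p^\pm(E)$ are non-zero, then $E(F_\infty)$ is finitely generated.
\end{lettertheorem}

We do not prove the opposite divisibility in Conjecture \ref{conj}, nor that $L_p^\pm(E)$ is always non-zero.

\subsection{Outline of the paper}

Write a character of $K$ of $p$-power order as $\chi\psi$, with $\chi$ coming from $F$ and $\psi$ anticyclotomic. The twist of $E$ by $\chi\psi$ is not self-dual, but it becomes so over the totally real field cut out by $\chi$. Over that field we can use the level-raising method of Bertolini and Darmon \cite{BD}, which was extended to totally real fields in \cite{Lon,Nek12,Wang}. It shows that a Selmer class for $\chi\psi$ forces the \emph{product} $\prod_aL(E/K,\chi^a\psi,1)$ to vanish (\S\ref{s:Heeg}). The difficulty is to decide which factor vanishes, and to count multiplicities.

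We do both by deforming $\psi$ in families ramified at auxiliary primes (\S\ref{s:fam}). With enough such primes, the determinant of the Selmer complex becomes square-free near a given point, and each of its components through that point contains a zero of an auxiliary Euler factor. These zeros occur only for $a=\pm1$, and those two factors agree by the functional equation. For this to be useful, the other factors must not vanish identically. We prove this in \S\ref{s:NV}, by a congruence between Rankin--Selberg kernels. Theorem \ref{B} is proved over $K$ in \S\ref{s:K}, and in \S\ref{s:F} we descend to $F$ by comparing two choices of $K$.

Our families are obtained by patching in the manner of Taylor and Wiles. Related constructions are Sweeting's ultraprimes \cite{Swe}, the horizontal $p$-adic $L$-functions of \cite{KN}, and the tame deformation in OpenAI's work on the $p$-converse theorem, as explained in \cite{BT}. Our Chebotarev arguments follow \cite{MR}. Base change is applied to main conjectures in a different way in \cite{Wan,BCS}.

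\section{Preliminaries I: signed \texorpdfstring{$p$-adic $L$}{p-adic L}-functions}\label{s:L}

\subsection{Conventions}\label{ss:conv}

We assume (H1)--(H4) throughout, and fix a sign $s$ and an isomorphism $\overline\QQ_p\cong\CC$. We put $T=T_pE$. We write $\cO$ for the integers of a finite extension of $\Qp$, enlarged when necessary, and $\varpi$ for a uniformiser. The symbol $\doteq$ denotes equality up to a unit.

Let $\fn^-=1$ if $d$ is even, and let $\fn^-$ be a fixed multiplicative prime if $d$ is odd. Write $\fn=\fn^+\fn^-$. A CM quadratic extension $K/F$ is \emph{admissible} if the primes dividing $p\fn^+$ split in it and those dividing $\fn^-$ are inert. The root number of $E/K$ is then $+1$.

In \S\S\ref{s:L}--\ref{s:fam}, $\cF$ is $F$ or an admissible $K$. The constructions of \S\S\ref{s:L}--\ref{s:Sel} also apply to the quadratic twist $E^K/F$. A prime $v$ of $\cF$ is \emph{good} if it is a prime of good reduction not dividing $p$. It is \emph{neutral} if moreover $\rho(\Fr_v)\equiv-1\bmod p$, where $\Fr_v$ is the arithmetic Frobenius. For good $v$, of norm $q_v$, put
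\[ P_v=1-a_vq_v^{-1}\Fr_v+q_v^{-1}\Fr_v^2. \]
For a finite set $S$ of good primes, let $G_S$ be as in Theorem \ref{B} and $\Lambda_S=\Zp[[G_S]]$. If $v\notin S$, then $P_v\in\Lambda_S$ is a unit when $v$ is neutral, and by the Hasse bound it never vanishes at a character of finite order. Unless its target is specified, a \emph{character} is a finite-order character of some $G_S$.

The group $\SL_2(\Zp)$ is perfect. So in applications of the Chebotarev theorem we may prescribe a Frobenius element on $E[p^N]$ and on any solvable extension independently, provided the two prescriptions agree on $\mu_{p^N}$. We use this freely.

\subsection{Mazur--Tate elements}

For an ideal $\fm$ coprime to the conductor, let $G(\fm)$ be the $p$-part of the ray class group modulo $\fm$. For $v\mid\fm$, let $m_v=\ord_v\fm$, let $e_v$ be an additive character of conductor $\cO_v$, and let $\cW_v$ be the spherical Kirillov function, with value $a_{v^k}q_v^{-k}$ on $\varpi_v^k\cO_v^\times$ for $k\ge0$.

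We recall the theory of modular symbols over number fields \cite{MT,Har,Dep}. There is a period $\Omega\in\CC^\times$, independent of $\fm$, and there are elements $\Theta_\fm\in\Zp[G(\fm)]$, such that
\begin{equation}\label{eq:MT}
\xi(\Theta_\fm)=\frac{L^{\fm}(E/\cF,\xi,1)}{\Omega}\prod_{v\mid\fm}\int_{\cF_v^\times}\cW_v(\varpi_v^{m_v}y)\,e_v(y)\,\xi_v(y)\,d^\times y
\end{equation}
for every character $\xi$ of $G(\fm)$. Here a superscript denotes removal of Euler factors, and $1+\varpi_v^{m_v}\cO_v$ has volume $1$. We fix any such $\Omega$. The image of $\Theta_{\fm v}$ in $\Zp[G(\fm)]$ is
\begin{equation}\label{eq:rel}
(a_v-\Fr_v-\Fr_v^{-1})\Theta_\fm\quad\text{if }v\nmid\fm,\qquad\qquad a_v\Theta_\fm-\rN_v\Theta_{\fm/v}\quad\text{if }v\mid\fm,
\end{equation}
where $\rN_v$ is the sum of the images of the elements of $\ker\big((\cO_\cF/\fm)^\times\to(\cO_\cF/\fm v^{-1})^\times\big)$. The functional equation gives $\Theta_\fm^\iota\doteq\Theta_\fm$, where $\iota$ is inversion on $G(\fm)$.

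\subsection{Signed \texorpdfstring{$L$}{L}-functions}

For $w\mid p$, let $\gamma_w$ be the Artin symbol of $1+p\in\cF_w^\times$.

\begin{definition}
An integer $m\ge1$ \emph{has sign $s$} if $(-1)^m=s$. A character $\xi$ \emph{has sign $s$} if $\xi(\gamma_w)\ne1$ for all $w\mid p$, and for supersingular $w$ the order of $\xi(\gamma_w)$ is $p^m$ with $m$ of sign $s$.
\end{definition}

Twisting by highly ramified cyclotomic characters shows that an element of $\Lambda_S$ which vanishes at all characters of sign $s$ is zero.

For ordinary $w$, with unit root $\alpha_w$, put $\omega_{w,m}=\alpha_w^{m+1}$. For supersingular $w$ we have $a_w=0$, and we put
\[ \omega_{w,m}=(-1)^{\lfloor m/2\rfloor}\prod_{1\le j\le m,\ j\not\equiv m\ (2)}\Phi_{p^j}(\gamma_w). \]
If the $p$-part of the conductor of $\xi$ is $\ff_p(\xi)=\prod w^{m_w+1}$, put $\omega(\xi)=\prod_w\xi(\omega_{w,m_w})$. This is non-zero if $\xi$ has sign $s$. The next lemma is Pollack's argument \cite{Pol}, in several variables.

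\begin{lemma}\label{lem:pm}
Let $\fa$ be prime to $p$, and let $M$ have sign $s$. Suppose that the $\gamma_w$, for $w$ supersingular, generate a subgroup $\prod_w\ZZ/p^M$ of $G(\fa p^{M+1})$. Let $\Theta'_\fm\in\Zp[G(\fa\fm)]$, for $\fm\mid p^{M+1}$, satisfy \eqref{eq:rel}. Then there is $\cL^{(M)}\in\Zp[G(\fa p^{M+1})]$ with $\xi(\cL^{(M)})=\xi(\Theta'_{\ff_p(\xi)})/\omega(\xi)$ for every character $\xi$ of this group of sign $s$.
\end{lemma}

\begin{proof}
At each ordinary $w$, replace $\Theta'_\fm$ by its \emph{stabilisation} $\alpha_w^{-\ord_w\fm}(\Theta'_\fm-\alpha_w^{-1}\rN_w\Theta'_{\fm/w})$. These elements are compatible under projection in the $w$-direction.

Now let $w$ be supersingular, and let $\xi(\gamma_w)$ have order $p^j>1$. For $k\ge j$, let $t_k$ be the value at $\xi$ of the element of level $w^{k+1}$, the level at other primes being fixed. By \eqref{eq:rel} we have $t_{j+1}=0$ and $t_{k+2}=-pt_k$. So the element of top level is divisible by $\omega_{w,M}$. The group ring is free over $\bigotimes_w\Zp[\gamma_w]/(\gamma_w^{p^M}-1)$, so this element is divisible by the product of the $\omega_{w,M}$ over supersingular $w$. Let $\cL^{(M)}$ be a quotient. The formula follows, since $\xi(\omega_{w,k+2})=-p\,\xi(\omega_{w,k})$ for $k\ge j$.
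\end{proof}

For $\xi_v$ of conductor exponent $c$, put $n=\max(c,1)$ and $g_v(\xi)=\sum_{a\in(\cO_v/\varpi_v^n)^\times}e_v(a\varpi_v^{-n})\xi_v(a\varpi_v^{-n})$.

\begin{proposition}\label{prop:L}
There is a unique $\cL_S\in\Lambda_S$ such that, for every $\xi$ of sign $s$,
\[ \xi(\cL_S)=\frac{\prod_{v\in S}g_v(\xi)\prod_{w\mid p}g_w(\xi)}{\omega(\xi)}\cdot\frac{L^S(E/\cF,\xi,1)}{\Omega}. \]
For good $v\notin S$, the image of $\cL_{S\cup\{v\}}$ in $\Lambda_S$ is $-\Fr_v^{-1}P_v\cL_S$.
\end{proposition}

\begin{proof}
Identify $S$ with the product of its primes. For $\fm\mid p^\infty$, define $\Theta^S_\fm$ by the formula \eqref{eq:MT} for $\Theta_{S\fm}$, with the integral at each $v\in S$ restricted to $\varpi_v^{-1}\cO_v^\times$. The restricted integral is $g_v(\xi)$. The discarded part of $\cW_v(\varpi_vy)e_v(y)$ is $q_v^{-1}(a_v\cW_v(y)-\cW_v(y/\varpi_v))$. Hence $\Theta^S_\fm$ has coefficients in $\Zp$, and
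\begin{equation}\label{eq:depl}
\Theta^S_\fm\equiv\Theta_{S\fm}\bmod(\rN_v:v\in S).
\end{equation}

Given $M$, Kummer theory provides a finite set $S'$ of neutral primes for which $\cO_\cF^\times/p^M\to\prod_{v\in S'}(\cO_\cF/v)^\times/p^M$ is injective. Then Lemma \ref{lem:pm} applies with $\fa=SS'$ and $\Theta'=\Theta^{S\cup S'}$. Project the resulting element to $G(Sp^{M+1})$, divide by the units $-\Fr_v^{-1}P_v$ for $v\in S'$, and lift to $\Lambda_S$. Any limit point as $M\to\infty$ has the required values. The other assertions follow from the formula.
\end{proof}

We define $L_p^s(E)$ to be the image of $\cL_\varnothing$ in $\Lambda$, for $\cF=F$. Note that for $v\in S$ the function $g_v$ is given by a \emph{unit} of $\overline\ZZ_p[G_S]$, since its augmentation is $-1$.

\section{Preliminaries II: Selmer complexes}\label{s:Sel}

\subsection{Local conditions at \texorpdfstring{$p$}{p}}

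Let $w\mid p$, and let $\Lambda_w$ be the Iwasawa algebra of the maximal abelian pro-$p$ extension of $\cF_w$. Galois groups act on Iwasawa algebras by the tautological character. By (H3) we have $E(\cF_w)[p]=0$. So the cohomology of $T\otimes\Lambda_w$ is concentrated in degree $1$, where it is free of rank $2[\cF_w:\Qp]$. We shall define a direct summand $H^s_w$ of half this rank.

If $w$ is ordinary, put $H_w^s=H^1(\cF_w,T^+\otimes\Lambda_w)$, where $T^+$ is the Tate module of the formal group. This is a direct summand by (H3).

If $w$ is supersingular, let $k_0/\Qp$ be unramified of $p$-power degree, and let $k_m$ be the layers of its cyclotomic $\Zp$-extension. Put
\[ E^s(k_m)=\{Q\in E(k_m):\Tr_{k_m/k_j}Q\in E(k_{j-1})\text{ for all $1\le j\le m$ of sign $-s$}\}. \]
By a theorem of Kim (\cite[Theorem 2.8]{Kim}; see also \cite{KO}), the Pontryagin dual of $E^s(k_\infty)\otimes\Qp/\Zp$ is free of rank $[k_0:\Qp]$ over $\Zp[[\Gal(k_\infty/k_0)]]$. Its coinvariants are therefore the dual of $E(k_0)\otimes\Qp/\Zp$, which is free of rank one over $\Zp[\Gal(k_0/\Qp)]$. So it is free of rank one over $\Zp[[\Gal(k_\infty/\Qp)]]$. We let $H^s_w$ be the annihilator of the groups $E^s(k_\infty)\otimes\Qp/\Zp$, for all $k_0$.

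In both cases, the specialisation of $H^s_w$ at the trivial character is the Kummer image of $E(\cF_w)$.

\begin{lemma}\label{lem:loc}
Let $H/\cF_w$ be a finite abelian $p$-extension, and $\gamma$ an element of order $p$ in its inertia group. If $w$ is supersingular, suppose the ramification index is $p^m$ with $m$ of sign $s$. Let $A$ be a quotient of $\cO$, and $\nu:\Gal(H/\cF_w)\to A^\times$ a homomorphism. Then, for every $z\in H^s_w\otimes_\nu A$, the class $(\nu(\gamma)-1)\res_H(z)$ is orthogonal to $E(H)$.
\end{lemma}

\begin{proof}
For $Q\in E(H)$, the point $(\gamma-1)Q$ lies in the formal group if $w$ is ordinary. If $w$ is supersingular, then $H\subset k_m$ for a suitable $k_0$, and this point has trace zero to $k_{m-1}$, so it lies in $E^s(k_m)$. In either case it is orthogonal to the image of $H^s_w$ in $H^1(H,T)$. Now $\res_H(z)$ is an $A$-linear combination of elements of this image, and $\gamma$ acts on it by $\nu(\gamma)^{-1}$.
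\end{proof}

\subsection{The global complex}

Let $C^\bullet_S$ be the Selmer complex \cite{Nek06} of $T\otimes\Lambda_S$ with the conditions $H^s_w$ at $p$, the relaxed condition at $S$, and the unramified condition at the other good primes. By (H3), the local cohomology at the bad primes vanishes.

Since $E[p]$ is irreducible, $C_S^\bullet$ is perfect with amplitude $[1,2]$. Its Euler characteristic is zero, and its formation commutes with change of coefficients. So it is represented by a square matrix over $\Lambda_S$. We write $\cC_S$ for the determinant of this matrix. It is well-defined up to units and generates the Fitting ideal of $H^2(C_S^\bullet)$. Thus Theorem \ref{B} says that $\cC_S\mid\cL_S$.

We use the following standard facts, with any coefficient module $W$ obtained by base change from $T\otimes\Lambda_S$.
\begin{enumerate}[(S1)]
\item $H^1(C^\bullet_S)$ injects into $H^1(\cF,W)$, and $H^2(C_S^\bullet)$ surjects onto $\bigoplus_{v\in S}H^2(\cF_v,W)$. If $W$ is finite, with Cartier dual $W^*$, the dual of $H^2(C_S^\bullet)$ maps to $H^1(\cF,W^*)$ with kernel $\bigoplus_{v\in S}H^0(\cF_v,W^*)$.
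\item For good $v\notin S$, the cone of $C^\bullet_S\to C^\bullet_{S\cup\{v\}}$ is $[W(-1)\xrightarrow{\Fr_v-1}W(-1)]$, in degrees $1,2$. The connecting map to $H^2(C_S^\bullet)$ is dual to localisation at $v$. In particular, the image of $\cC_{S\cup\{v\}}$ in $\Lambda_S$ is $P_v\cC_S$ up to a unit.
\item For $\cF=F$ we have $H^2(C^\bullet_\varnothing\otimes\Lambda)=X^s(E/F_\infty)$. This is the dual of the Selmer group defined by $E^s$ at the supersingular primes and by the Kummer conditions elsewhere, with $\Gamma$ acting by $(\gamma x)(z)=x(\gamma z)$.
\end{enumerate}

\section{Interlude: tame families}\label{s:fam}

\subsection{Families}

Let $\cH_N$ be obtained from $\cF$ by adjoining the $p^N$-th roots of all $x\in\cF^\times$ whose divisor is divisible by $p^N$. It is a finite solvable extension, containing $\mu_{p^N}$ and unramified at the finite primes not dividing $p$. If a good prime $w$ splits completely in $\cH_N$, then $(\cO_\cF/w)^\times/p^N\cong\ZZ/p^N$ injects into $G(w)/p^N$. So there is a homomorphism
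\begin{equation}\label{eq:lambda}
\lambda_w^0:G_\cF\to\ZZ/p^N,\quad\text{surjective on inertia at $w$ and unramified elsewhere.}
\end{equation}
If $\cF=F$, put $\lambda_w=\lambda_w^0$. If $\cF=K$, we require $w\ne\bar w$ and put $\lambda_w=\lambda_w^0-(\lambda_w^0)^c$, where $c$ is complex conjugation. We call $w$, together with $\lambda_w$, an \emph{auxiliary prime of level $N$}.

\begin{definition}
A \emph{family} is a sequence, indexed by $N$, of $r$-tuples $(w_1,\dots,w_r)$ of auxiliary primes of level $N$, lying over distinct primes of $F$ whose norms tend to infinity with $N$. We put $R=\Zp[[X_1,\dots,X_r]]$ and
\[ \Psi_N=\prod_i(1+X_i)^{\lambda_{w_i}}:G_\cF\to(R/\fm_R^N)^\times, \]
and we let $Q_N$ be the set of primes at which some $\lambda_{w_i}$ is ramified.
\end{definition}

We usually suppress $N$ from the names of the primes. Push $\cL_{S\cup Q_N}$ and $C^\bullet_{S\cup Q_N}$ forward along the product of $\Psi_N$ and the projection to $G_S$. By (S2), the resulting complexes are represented by matrices of bounded size. So, on passing to a subsequence, we obtain a limit matrix over $\Lambda_S[[X]]$, with determinant $\bC_S$, and a limit $L$-function $\bL_S\in\Lambda_S[[X]]$. Similarly, any sequence of Euler factors, or of morphisms between complexes of bounded size, may be assumed to converge. We pass to subsequences without further mention. After reducing the $N$-th term to level $N$, we may assume that it agrees with the limit modulo the $N$-th power of the maximal ideal.

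For a character $\xi$ with values in $\cO$, we write $\bC(\xi),\bL(\xi)\in\cO[[X]]$ for the specialisations of $\bC_S,\bL_S$ at $\xi$, \emph{where $S$ is the set of good primes at which $\xi$ ramifies}. Proposition \ref{prop:L} and (S2) give:
\begin{equation}\label{eq:euler}
\parbox{0.85\textwidth}{Enlarging $S$ multiplies both specialisations at $\xi$ by the same Euler factors. Setting $X_i=0$ gives the elements for the family without $w_i$, multiplied by the limit of $P_{w_i}$ (or of $P_{w_i}P_{\bar w_i}$ if $\cF=K$).}
\end{equation}
These equalities are up to units.

A \emph{point} is a continuous homomorphism $t:\cO[[X]]\to\cO$, after enlarging $\cO$. It is \emph{regular} if at each prime of $Q_N$ either the corresponding variable or the limit Euler factor is non-zero at $t$. At a regular point, the local cohomology of $T\otimes\xi\Psi_N\bmod\varpi^N$ at the primes of $S\cup Q_N$ is killed by a power of $p$ independent of $N$. In every family we use, the Euler factors at $w_i$ and $\bar w_i$ are non-zero modulo $X_i$. So the non-regular points have codimension at least $2$.

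\subsection{Kolyvagin primes}

We call an auxiliary prime $w$ a \emph{Kolyvagin prime} if $\rho(\Fr_w)$ is a non-trivial unipotent matrix modulo $p$. Let $\tau_w$ generate the pro-$p$ part of tame inertia, with $\lambda_w(\tau_w)=1$, and let $\sigma_w$ be a Frobenius lift with $\lambda_w(\sigma_w)=0$. Let $y_w$ be the variable attached to $w$, and $x_w=\det(\sigma_w-1\mid T\otimes\xi\Psi_N)$.

Since $q_w\equiv1\bmod p^N$, the local cohomology at $w$ is computed by the Koszul complex of the commuting operators $\sigma_w-1$ and $\tau_w-1=y_w$. The first has rank one over the residue field. So the complex is equivalent to the Koszul complex of $(x_w,y_w)$ on the coefficient ring, with last differential
\[ (\ev_w,\partial_w)\longmapsto y_w\ev_w-x_w\partial_w. \]
Where $x_w=y_w=0$, the two coordinates of a class $z\in H^1(\cF_w,W)$ are $\ev_w(z)=z(\sigma_w)\in W/(\sigma_w-1)W$ and $\partial_w(z)=z(\tau_w)$. The same applies to $\bar w$. Passing to the limit and taking a minimal model of the global complex, we obtain:

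\begin{lemma}\label{lem:det}
Let $\mathfrak q$ be a prime ideal of $\cO[[X]]$, and $I$ a set of Kolyvagin primes with $x_w,y_w\in\mathfrak q$. Suppose that, over the residue field of $\mathfrak q$, the global $H^2$ maps isomorphically to the sum of the local $H^2$ at $I$. Then in $\cO[[X]]_{\mathfrak q}$ we have
\[ \bC(\xi)\doteq\det\big(\diag(y_w)M-\diag(x_w)M'\big), \]
where $M$ and $M'$ reduce to the maps $(\ev_w)_{w\in I}$ and $(\partial_w)_{w\in I}$ on $H^1$ over the residue field.\qed
\end{lemma}

\begin{lemma}\label{lem:cheb}
Let $A$ be a quotient of $\cO/p^N$. For $j=1,2,3$, let $\nu_j:G_\cF\to A^\times$ be homomorphisms, $W_j=T\otimes A(\nu_j)$ and $z_j\in H^1(\cF,W_j)$. Suppose that $z_3=0$, or that $\nu_3\not\equiv\nu_1,\nu_2\bmod\varpi$. Let $D_0/\cF$ be a finite solvable Galois extension. Let $\tau\in G_\cF$ act trivially on $\mu_{p^N}$ and lie in the kernel of each $\nu_j$. Let $g\in\SL_2(\Zp)$ map to $\stbt1101\in\SL_2(A)$.

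Then there are infinitely many primes $w$ of degree one, with Frobenius $\tau$ on $D_0$ and $g$ on $E[p^N]$, such that $\ev_w(z_j)$ has the same annihilator as $z_j$ for $j=1,2$, and $\ev_w(z_3)=0$.
\end{lemma}

\begin{proof}
Enlarge $D_0$ so that the $\nu_j$ factor through it, put $D=D_0(E[p^N])$, and modify $\tau$ so that it acts as $g$. Some central element of $\Gal(D/\cF)$ acts as $-1$ on the $W_j$. So restriction to $D$ is injective on $H^1$ of any quotient of $W_j$. It follows that $z_j(\tau)\in z_j(G_D)+(\tau-1)W_j$. It also follows that the $A$-span of $z_j(G_D)$, being stable under $\SL_2(\Zp)$, is $\fa_jW_j$ for an ideal $\fa_j$ with the same annihilator as $z_j$.

If $\Fr_w=\gamma\tau$ with $\gamma\in G_D$, then $\ev_w(z_j)=z_j(\gamma)+z_j(\tau)$ in $W_j/(\tau-1)W_j\cong A$. For $j=1,2$, the set of $\gamma$ for which this fails to generate $\fa_j$ is empty or a coset of a subgroup of index at least $p$. Two such cosets do not cover $G_D$. Finally, $W_3$ has no composition factor in common with $W_1\oplus W_2$ when the $\nu_j$ are distinct quadratic characters modulo $\varpi$, which is the only case in which we shall take $z_3\neq0$ and the only case in which we assert this part of the lemma. So $z_3(\gamma)\in z_3(G_D)$ can be chosen independently, and we choose it to make $\ev_w(z_3)=0$.
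\end{proof}

\subsection{Testing divisibility at characters}

\begin{lemma}\label{lem:W}
Let $S$ be a finite set of good primes, split over $F$ if $\cF=K$. There is a family such that:
\begin{enumerate}[(i)]
\item the image of $\bC_S$ in $\Fp[[X]]$ is non-zero;
\item at $X=0$, the limit Euler factors are non-zero at every character;
\item its primes split in any given quadratic extension of $F$, for large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $S=\varnothing$. For a set $Q$ of Kolyvagin primes, let $\mathrm{Sel}(Q)$ be the $p$-Selmer group of $E/F$ with the condition at $w\in Q$ changed to $\ev_w=0$. The local $H^1$ at a Kolyvagin prime is a hyperbolic plane, with isotropic lines $\ev_w=0$ and $\partial_w=0$. By global duality, the Selmer group relaxed at a new prime $w$ maps onto one of these lines. So adding $w$ to $Q$ lowers $\dim\mathrm{Sel}(Q)$ by one if $\ev_w$ is non-zero on $\mathrm{Sel}(Q)$, and raises it by one otherwise.

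We apply Lemma \ref{lem:cheb} repeatedly, with $A=\Fp$, $\tau=1$ and $g=\stbt{1+p}1p1$. We take $D_0$ to contain $\cH_N$ and the first $N$ quadratic extensions of $F$ in some enumeration. If $\cF=F$, we reach $\mathrm{Sel}(Q)=0$ in a number of steps independent of $N$. If $\cF=K$, we treat $E$ and $E^K$ together. Their $p$-Selmer ranks have the same parity, by the $p$-parity theorem \cite{Nek13} and the Cassels pairing. We lower both ranks when both are positive, and the larger one when the other is zero. Thus we reach zero for both.

Now $(\ev_w)_{w\in Q_N}$ is injective on the residual $H^1$. By (S1) and the vanishing of the Euler characteristic, Lemma \ref{lem:det} applies at the maximal ideal, with $I=Q_N$ and $M$ invertible. Modulo $p$ we have $x_w=(\Psi(\sigma_w)-1)^2\in(X)^2$. So the image of $\bC_\varnothing$ has initial form $\prod y_w$, up to a scalar. This is (i). Condition (ii) holds since $1-(2+p)\zeta+\zeta^2\ne0$ for every root of unity $\zeta$.

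For general $S$, the image of $\bC_S$ is that of $\bC_\varnothing\prod_{v\in S}\Psi(P_v)$. It suffices to add, for each $v\in S$, a neutral auxiliary prime $u$ for which $\lambda_u(\Fr_v)$ is a unit. Write $v^h=(b)$, and put $b'=b$ if $\cF=F$ and $b'=b/\bar b$ if $\cF=K$. Choose $u$ whose Frobenius on $D_0(b'^{1/p^N})$ generates a Sylow $p$-subgroup of inertia at $v$. Then $u$ splits in $\cH_N$ and in the quadratic extensions, and $b'$ maps to $h$ times a generator in $(\cO_\cF/u)^\times/p^N$. By reciprocity, $h\lambda_u(\Fr_v)$ is $h$ times a unit. So $\lambda_u(\Fr_v)$ is a unit for large $N$.
\end{proof}

Given (i), the Weierstrass division theorem, applied after a change of variables, shows that $\Lambda_S[[X]]/\bC_S$ is a product of copies of $\Lambda_S$. Let $\mathfrak J_S\subset\Lambda_S$ be the ideal generated by the coordinates of $\bL_S$. The specialisation $\xi(\bC_S)$ is prime to $\varpi$. So \eqref{eq:euler} gives the first of the following implications:
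\begin{equation}\label{eq:glue}
\bC(\xi)\mid\bL(\xi)\text{ in }\cO[[X]][1/p]\ \Longrightarrow\ \xi(\mathfrak J_S)=0;\qquad\qquad\mathfrak J_S=0\ \Longrightarrow\ \cC_S\mid\cL_S.
\end{equation}
For the second, set $X=0$ and cancel the Euler factors, which are not zero-divisors by (ii). Since $\cO[[X]][1/p]$ is normal, the divisibility $\bC(\xi)\mid\bL(\xi)$ can be checked in the local rings at regular points.

\subsection{Trivial zeros}

The next proposition is the main tool of the paper.

\begin{proposition}\label{prop:anchor}
Fix a family, a character $\xi$ and a regular point $t$. If $\cF=F$, put $\tau_0=1$. If $\cF=K$, let $\tau_0$ be an element of the inertia group at a good prime, with $\xi(\tau_0)=1$ and $\xi^c(\tau_0)\ne1$.

Then we can enlarge the family by $k\ge0$ neutral primes, with variables $U_i$, and $k$ Kolyvagin primes $w_i$, with variables $y_i$, so that the following hold. We mark objects of the enlarged family with a tilde, and extend $t$ by $U=y=0$.
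\begin{enumerate}[(a)]
\item The new primes split in any given quadratic extension of $F$ for large $N$, if $\cF=F$. For any character $\xi'$, the limit Euler factors at $w_i$ and (if $\cF=K$) at $\bar w_i$ are
\[ \big(\xi'(\tau_0)(1+U_i)-1\big)^2\quad\text{and}\quad\big(\xi'^c(\tau_0)(1+U_i)^{-1}-1\big)^2\quad\text{modulo }(y_1,\dots,y_k). \]
For $\xi$ itself, $x_{w_i}=V_i^2$ with $V_i\equiv U_i\bmod(y_1,\dots,y_k)$.
\item Each prime factor $\wp$ of $\widetilde\bC(\xi)$ which vanishes at $t$ has multiplicity one, and lies in one of the ideals $(V_i,y_i)$.
\item If all these factors divide $\widetilde\bL(\xi)$, then $\bC(\xi)\mid\bL(\xi)$ in the local ring at $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_t^\bullet$ be the limit complex at $t$, and $k$ the common rank of its $H^1$ and $H^2$. Let $D_0$ contain $\cH_N$, the fields cut out by the old $\lambda$'s, and the first $N$ finite abelian extensions of $\cF$ in some enumeration. Choose neutral primes $u_1,\dots,u_k$ split in $D_0$, and adjoin to $D_0$ the fields cut out by the $\lambda_{u_i}$. Adding these primes to the family does not change $C_t^\bullet$.

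We choose $w_1,\dots,w_k$ successively by Lemma \ref{lem:cheb}, with $A=\cO/\varpi^N$, $g=\stbt1101$ and $\tau=\tau_0\tau_{u_i}$. Here $\tau_{u_i}$ is an inertia element at $u_i$ with $\lambda_{u_i}(\tau_{u_i})=1$. The element $\tau$ is trivial on $\cH_N$, and is killed by $\xi$ and by the old $\lambda$'s. This gives (a), with $1+V_i$ the limit of $\xi\widetilde\Psi_N(\sigma_{w_i})$.

At the $i$-th step, take a non-zero $z\in H^1(C_t^\bullet)$ killed by the limits of the earlier maps $\ev_{w_j}$. Take also a non-zero $z^*\in\Hom(H^2(C_t^\bullet),\cO)$ which kills the images of the limits of the earlier connecting maps in (S2). By (S1) and the regularity of $t$, their reductions modulo $\varpi^N$ give Galois cohomology classes with annihilators contained in $(\varpi^{N-c})$, for a constant $c$. We apply the lemma to these two classes. In the limit, $\ev_{w_i}(z)\ne0$, and $z^*$ is non-zero on the image of the connecting map at $w_i$.

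Thus, after inverting $p$, the $\ev_{w_i}$ identify $H^1(C_t^\bullet)$ with $\cO[1/p]^k$, and the connecting maps identify $\cO[1/p]^k$ with $H^2(C_t^\bullet)$. If $\cF=K$, the primes $\bar w_i$ contribute nothing, because their Euler factors are non-zero at $t$. By (S2), the enlarged complex at $t$ has the same $H^1$, and its $H^2$ is the sum of the local $H^2$ at the $w_i$. So Lemma \ref{lem:det} applies with $M$ invertible. Since $x_{w_i}=V_i^2$, we deduce that $\widetilde\bC(\xi)$ has initial form $y_1\cdots y_k$ at $t$, up to a scalar, and lies in each prime ideal $(V_i,y_i)$.

The initial forms of the prime factors vanishing at $t$ are therefore products of the $y_i$ over the parts of a partition of $\{1,\dots,k\}$. In particular these factors are distinct. For each $i$, some factor lies in $(V_i,y_i)$. As $X-t,V,y$ are local coordinates at $t$, its initial form must involve $y_i$. This proves (b).

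For (c), we have $\widetilde\bC(\xi)\mid\widetilde\bL(\xi)$ at $t$ by (b). Set $y=0$, cancel the non-zero Euler factors using \eqref{eq:euler}, and then set $U=0$.
\end{proof}

\section{Heegner points over cyclic extensions}\label{s:Heeg}

\subsection{The statement}

In \S\S\ref{s:Heeg}--\ref{s:K} we fix an admissible $K$, and consider only characters of $K$ which are unramified at the non-split primes. Let $B\supset K$ be the totally definite quaternion algebra over $F$ of discriminant $\fn^-$. At split primes we identify $B_v$ with $M_2(F_v)$ so that $K_v$ is diagonal.

Each character of $K$ is uniquely $\xi=\chi\psi$, where $\chi$ is the restriction of a character of $F$ and $\psi^c=\psi^{-1}$. Put $\xi_a=\chi^a\psi$, for $a$ modulo the order of $\chi$. We call $\xi$ \emph{dominant} if it has sign $s$ and, for every $w\mid p$, the order of $\psi(\gamma_w)$ exceeds that of $\chi$. Then all the $\xi_a$ have sign $s$. Let $\Sigma$ be the set of good primes of $K$ at which $\chi$ or $\psi$ ramifies.

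\begin{proposition}\label{prop:Z}
Let $\xi$ be dominant. In any family, if $\bC(\xi)$ vanishes at a regular point $t$, then so does $\prod_a\xi_a(\bL_\Sigma)$.
\end{proposition}

The rest of this section is the proof. The letter $c$ denotes integers independent of $N$ and of the prime $\ell$ chosen below.

Let $F'$ be the totally real cyclic extension cut out by $\chi$, and put $K'=KF'$ and $B'=B\otimes F'$. By cyclic base change and the Jacquet--Langlands correspondence, $E/F'$ gives a $\ZZ$-valued newform $\phi'\neq0$ on $\cS=B'^\times\backslash\widehat B'^\times/\widehat F'^\times U$. Here $U$ is the unit group of an Eichler order containing $\cO_{K'}$. We shrink $U$ above one prime $v_0$ of $F$, neutral and split in $K$, so that the arithmetic groups below are torsion-free modulo centre.

Fix an ideal $\fc$ of $F'$, divisible by the conductor of $\psi|_{K'}$, whose prime factors are those above $p$ and $\Sigma$. Let $\fc_N$ be its product with the primes of $F'$ above $Q_N$. For $b\in\fc_N^{-1}/\cO_{F'}$, let $g_b=\stbt1b01\in\prod_{v\mid\fc_N}B_v'^\times$. Let $\cG_N$ be the ring class group of $K'$, modulo $\widehat F'^\times$, whose conductor is $\fc_N$ times a large fixed power of $v_0$. For a homomorphism $\nu$ on $\cG_N$ we put
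\[ \theta_b(\nu)=\sum_{a\in\cG_N}\phi'(ag_b)\nu(a). \]

\subsection{Waldspurger's formula}

Let $\varphi=\Nm(\fc_N)^{-1}\sum_be(-b)\,g_b\phi'$, where $e=\prod_{v\mid\fc_N}e_v$. Its Kirillov function at each $v\mid\fc_N$ is the characteristic function of $1+\fc_N\cO_v$. Let $\Psi$ be a complex character of $(\ZZ/p^N)^r$, regarded as a character of $K$ via the $\lambda_{w_i}$, and let $\nu=\psi\Psi|_{K'}$. Waldspurger's formula (\cite{Wal}, \cite[Theorem 1.4]{YZZ}) gives
\begin{equation}\label{eq:wald}
\Big|\sum_{a\in\cG_N}\varphi(a)\nu(a)\Big|^2=C\cdot L^{\fc_N}(E/K',\nu,1)=C\cdot\prod_aL^{\Sigma\cup Q_N}(E/K,\xi_a\Psi,1),
\end{equation}
where $C\ne0$ is independent of $N$ and $\Psi$.

To check this independence, note that all the primes $v\mid\fc_N$ split in $K'$. At such a prime the local toric integral is the square of the absolute value of the Mellin transform of the Kirillov function. So the normalised local factor is $\operatorname{vol}(1+\fc_N\cO_v)^2$ divided by the local $L$-factor, and the volume cancels when the period integral is written as a sum over $\cG_N$. At the other split primes we have a newvector and an unramified character. At non-split primes $\nu_v=1$, and $\phi'$ is a test vector \cite{GP}.

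Compare \eqref{eq:wald} with Proposition \ref{prop:L}. As functions of $\Psi$, the Gauss sums at $\Sigma\cup Q_N$ are units in the group ring, and those at $p$ are constants times group elements. So in $\overline\ZZ_p[(\ZZ/p^N)^r]$,
\begin{equation}\label{eq:ideal}
p^c\prod_a\xi_a\Psi(\cL_{\Sigma\cup Q_N})\ \text{ lies in the ideal generated by the products }\ \theta_b(\nu)\theta_{b'}(\nu^{-1}).
\end{equation}

From now on, let $A=\cO/\varpi^N$, and let $\nu:G_K\to A^\times$ be the specialisation of $\xi\Psi_N$ at $t$. Its restriction to $K'$ factors through $\cG_N$. Since $\bC(\xi)(t)=0$, the Selmer complex has a class $z\in H^1(K,T\otimes A(\nu))$ with annihilator zero. By \eqref{eq:ideal}, it suffices to prove that $p^c\theta_b(\nu)\theta_{b'}(\nu^{-1})z=0$, and to let $N\to\infty$.

\subsection{Level raising}

Fix $\mu\in\mu_{p-1}(\Zp)$ with $\mu^2\ne1$. Let $\ell$ be a prime of $F'$ of large norm, inert in $K'$, whose Frobenius acts on $E[p^N]$ as $\epsilon\diag(\mu,1)$ with $\epsilon=\pm1$. Let $Y/F'$ be the Shimura curve of level $\widehat F'^\times U$ for the algebra obtained from $B'$ by switching the invariants at $\ell$ and at one real place. Let $J$ be its Jacobian. We recall the following consequences of the work of Carayol and of the \v Cerednik--Drinfeld uniformisation; see \cite[\S1]{Nek12} and \cite{Lon}.
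\begin{enumerate}[(a)]
\item $J$ has good reduction outside $\fn v_0\ell$, and satisfies the Eichler--Shimura relation.
\item Over $K'_\ell$, the curve $Y$ is semistable and $J$ has split toric reduction. The dual graph has vertices $\cS\times\ZZ/2$ and is bipartite, with adjacency given by $\rT_\ell$. The component group $\Phi$ is the quotient, by the image of the Laplacian, of the group of divisors on the graph having degree zero on each component.
\item For each $b$ there is a CM point $x_b\in Y$, defined over the ring class field with group $\cG_N$, whose conjugate by $a\in\cG_N$ specialises to the vertex $(ag_b,0)$.
\end{enumerate}
Let $\mathcal I$ be the kernel of the map from the Hecke algebra away from $p\fn v_0\ell$ to $\ZZ/p^N$ given by $E$.

\begin{lemma}
There is a $G_{F'}$-map $J[p^N]\to E[p^N]$ such that, for $Q\in J(K'_\ell)$, the singular part of the resulting Kummer class in $H^1(K'_\ell,E[p^N])$ is the value of $(\phi',\epsilon\phi')$ on the image of $Q$ in $\Phi$.
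\end{lemma}

\begin{proof}
Put $H_0=T_pJ/\mathcal I$. By (a), each $g\in G_{F'}$ satisfies on $H_0$ its characteristic polynomial on $E[p^N]$. Since $E[p]$ is absolutely irreducible, the quotient of the group algebra by these relations is $M_2(\ZZ/p^N)$; this follows from \cite{BLR} and Nakayama's lemma. So $H_0\cong E[p^N]\otimes Y_0$ for a $\ZZ/p^N$-module $Y_0$. In particular $H_0$ is unramified at $\ell$, and the singular quotient of $H^1(K'_\ell,H_0)$ is $Y_0$.

Let $\mathcal X$ be the cocharacter group of the torus in (b), tensored with $\Zp$. As $q_\ell^2\not\equiv1\bmod p$, the submodule $\mathcal X(1)\subset T_pJ$ is the direct summand on which a Frobenius lift of $K'_\ell$ acts by $q_\ell^2$. For the same reason, the $p$-completion of $J(K'_\ell)$ is $\Phi\otimes\Zp$, a quotient of $\mathcal X=H^1(K'_\ell,\mathcal X(1))$. It follows that the composite $\mathcal X/\mathcal I\to\Phi/\mathcal I\to Y_0$, in which the second arrow is the Kummer map, is an isomorphism. Hence $\Phi/\mathcal I\cong Y_0$.

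Since $a_\ell\equiv\epsilon(q_\ell+1)$, the function $(\phi',\epsilon\phi')$ is harmonic modulo $p^N$. It therefore defines a map $Y_0\to\ZZ/p^N$, and so a map $H_0\to E[p^N]$.
\end{proof}

The group of geometric components of $Y$ is independent of $\ell$. Fix a prime $v_1$ which is trivial in it. Then $\rT_{v_1}-q_{v_1}-1$ maps divisors to $J$, and acts on $\phi'$ by a fixed non-zero integer. Let $H/K'$ be the extension cut out by $\psi$ and the $\lambda_{w_i}$. Let $\kappa\in H^1(H,E[p^N])$ be the Kummer class of the trace to $H$ of $(\rT_{v_1}-q_{v_1}-1)x_b$. The sum of the local pairings of $\res_H(z)$ with $\kappa$ is zero, and we examine its terms.
\begin{itemize}
\item Above $\fn v_0$, the class $z$ is locally trivial.
\item At the good primes where $\xi$ ramifies, and at $Q_N$, the class $p^cz$ is locally trivial, because $t$ is regular.
\item At the other primes not dividing $p\ell$, both classes are unramified.
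\item Above $p$, the map $J[p^N]\to E[p^N]$ extends to the finite flat models after multiplication by a power of $p$ depending only on $F'$ \cite{VZ}. So $p^c\kappa$ is locally the Kummer class of a point of $E$. As $\xi$ is dominant, Lemma \ref{lem:loc} shows that the pairing is killed by $p^c$.
\item The prime $\ell$ of $K'$ splits completely in $H$. By (c) and the lemma, the terms above $\ell$ add up to a fixed non-zero multiple of $\theta_b(\nu^{\pm1})\operatorname{loc}_\ell(z)$, where $\operatorname{loc}_\ell(z)\in H^1_{\mathrm{ur}}(K'_\ell,T\otimes A)\cong A$. The sign depends only on the normalisation of class field theory.
\end{itemize}
So $z'=p^c\theta_b(\nu^{\pm1})z$ is locally trivial at every such $\ell$.

It remains to see that $z'=0$. Put $D=H(E[p^N])$. Choose $\sigma\in G_{F'}\setminus G_{K'}$ with $\rho(\sigma)=\diag(\mu,1)$, and $\delta\in G_H$ with $\rho(\delta)=-1$. Note that $\nu(\sigma^2)=1$. Let $\mathrm{pr}$ be the second coordinate on $T\otimes A$. By the Chebotarev theorem, $\mathrm{pr}\,z'((\sigma\gamma)^2)=0$ for all $\gamma\in G_D$. Subtracting the case $\gamma=1$ gives
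\[ \mathrm{pr}\,z'(\sigma\gamma\sigma^{-1})+\mathrm{pr}\,z'(\gamma)=0. \]
Replacing $\sigma$ by $\delta\sigma$ changes the sign of the first term. So $\mathrm{pr}\,z'(G_D)=0$. As $z'(G_D)$ is stable under $\SL_2(\Zp)$, it is zero. Restriction from $K$ to $D$ is injective because of the central element $\delta$, so $z'=0$. This proves Proposition \ref{prop:Z}.\qed

\section{Non-vanishing on anticyclotomic cosets}\label{s:NV}

Let $\Gamma^-\cong\Zp^d$ be the Galois group of the maximal anticyclotomic $\Zp$-power extension of $K$. Choose one prime of $K$ above each $\fp\mid p$. Let $I_\fp\subset\Gamma^-$ be its inertia group, and $\gamma_\fp\in I_\fp$ the element defined in \S\ref{s:L}. The product of the $I_\fp$ is direct and open in $\Gamma^-$. Put $\Gamma_m^-=\Gamma^-/\prod I_\fp^{p^m}$.

\subsection{Theta elements}

Let $\cT=K^\times/F^\times$, regarded as a torus over $F$. Let $\cR\subset\widehat B$ be an Eichler order of level $\fn^+$ containing $\widehat\cO_K$. Let $\phi$ be the $\ZZ$-valued newform of level $\cR^\times$ attached to $E$, normalised to be non-zero modulo $p$.

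For an ideal $\fc$ prime to $\fn$ and supported on split primes, put $\varsigma_\fc=\prod_{v\mid\fc}\stbt{\varpi_v^{\ord_v\fc}}101$ and $\cR_\fc=\varsigma_\fc\cR\varsigma_\fc^{-1}$. Then $\cR_\fc\cap\widehat K$ is the order $\widehat\cO_\fc$ of conductor $\fc$. Giving the image of $\widehat\cO_\fc^\times$ volume $1$, we define
\[ \theta_\fc=\int_{\cT(F)\backslash\cT(\widehat F)}\phi(a\varsigma_\fc)\,[a]\,da, \]
in the group ring over $\Zp$ of the ring class group. The stabilisers which occur have order prime to $p$, since $p\ge5$ is unramified in $F$. By the Hecke relations, these elements satisfy \eqref{eq:rel}.

The mod $p$ non-vanishing in the next proof is Vatsal's argument \cite{Vat}, as extended in \cite{PW} and \cite[\S6]{Hun}.

\begin{lemma}\label{lem:mu}
Let $\fc_0$ be a square-free product of good split primes. For all large $m$ of sign $s$, putting $\fc=\fc_0p^{m+1}$, we have
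\[ \theta_\fc\,\theta_\fc^\iota\cdot\prod_{\fp\mid p}(\gamma_\fp^{p^{m-1}}-1)\ne0\quad\text{in }\Fp[\Gamma_m^-]. \]
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem:pm} applies to the images of the $\theta_\fm$, for $\fm\mid p^\infty$, in the quotients of $\Gamma^-$. Let $\vartheta\in\Zp[[\Gamma^-]]$ be a limit point of the resulting elements. We claim that $\vartheta\not\equiv0\bmod p$.

Fix $\fp\mid p$. Let $\Delta$ be the torsion subgroup of the ring class group of conductor $\fp^\infty$, and project to the quotient by $\Delta$. At the other primes above $p$, this projection multiplies the stabilised theta element of level $p^{M+1}$ by a unit if the prime is ordinary, by (H3). If the prime is supersingular, it multiplies it by a unit times $p^{\lfloor M/2\rfloor}$, which is also the image of $\omega_{w,M}$ up to sign. So, for $m$ of sign $s$, the stabilised element of conductor $\fp^{m+1}$ is a multiple of the image of $\vartheta$. If the claim is false, then for infinitely many $n$ we have
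\begin{equation}\label{eq:vat}
\sum_{\tau\in\Delta}\phi^\dagger(a\tau\varsigma_{\fp^n})\equiv0\bmod p\quad\text{for all }a\in\widehat K^\times.
\end{equation}
Here $\phi^\dagger=\phi$ if $\fp$ is supersingular, and $\phi^\dagger=\phi-\alpha_\fp^{-1}\diag(\varpi_\fp^{-1},1)\phi$ otherwise.

Let $\Delta_0\subset\Delta$ consist of the elements represented by id\`eles with trivial $\fp$-component. It is the product of the groups of order $2$ generated by the uniformisers $\varpi_{K_v}$ at the ramified primes. So \eqref{eq:vat} is a sum over $\Delta/\Delta_0$ of values of $\phi_1=\prod_v(1+\varpi_{K_v})\phi^\dagger$. By the theorem of Cornut and Vatsal \cite[Corollary 2.10]{CV}, for large $n$ the set of tuples $(a\tau\varsigma_{\fp^n})_{\tau\in\Delta/\Delta_0}$, in a power of the Shimura set of any fixed level, is a union of fibres of the reduced norm. Varying one coordinate, we find that $\phi_1\bmod p$ factors through the reduced norm. Since $E[p]$ is absolutely irreducible, this forces $\phi_1\equiv0$.

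On the other hand, let $\varphi$ be a non-zero mod $p$ eigenform for $E[p]$, fixed by $\cR_v^\times\cong\GL_2(\cO_v)$, and let $g\in B_v^\times$ conjugate $\cR_v$ to an adjacent maximal order. If $g\varphi$ were a multiple of $\varphi$, then $\varphi$ would be fixed by $\SL_2(F_v)$, and would factor through the reduced norm by strong approximation. Applying this at one prime after another gives $\phi_1\not\equiv0$. This proves the claim.

Put $\vartheta'=\vartheta\prod_{v\mid\fc_0}(a_v-\Fr_v-\Fr_v^{-1})$. Frobenius elements at split primes are non-trivial in $\Gamma^-$. So $\vartheta'\vartheta'^\iota\ne0$ in the domain $\Fp[[\Gamma^-]]$. Evaluating at characters shows that $\theta_\fc$ and $\vartheta'\prod_\fp\omega_{\fp,m}$ agree in $\Zp[\Gamma_m^-]$ after multiplication by $\prod(\gamma_\fp^{p^{m-1}}-1)$. So the element in the lemma is a unit times $\vartheta'\vartheta'^\iota\prod(\gamma_\fp-1)^{k_\fp}$, with $k_\fp\le3p^{m-1}$. Since $p^m-3p^{m-1}\to\infty$, it is non-zero for large $m$.
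\end{proof}

\subsection{A congruence of Rankin--Selberg kernels}

We now twist Gross's kernel \cite{Gro}, written as a sum of orbital integrals as in \cite{Jac86}, by a character of $F$. This is a local version of Perrin-Riou's construction \cite{PR}. Its advantage here is that the level remains prime to $p$.

\begin{proposition}\label{prop:NV}
Let $S$ consist of good split primes, and let $\xi_0$ be a character of $G_S$. Then the element $\psi_1\mapsto\xi_0\psi_1(\cL_S)$ of $\cO[[\Gamma^-]]$ is non-zero.
\end{proposition}

\begin{proof}
Write $\xi_0=\chi\psi_0$. Let $\fc_0$ be the product of the primes below $S$. Take $m$ and $\fc$ as in Lemma \ref{lem:mu}, with $p^m$ larger than the order of $\xi_0$. Put $\psi=\psi_0\psi_1$, where $\psi_1$ is a character of $\Gamma_m^-$. Call $\psi_1$ \emph{primitive} if every $\psi_1(\gamma_\fp)$ has order $p^m$. Then $\chi\psi$ has sign $s$, so it suffices to find a primitive $\psi_1$ with $L(E/K,\chi\psi,1)\ne0$.

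\emph{Step 1: the untwisted kernel.} Let $f$ be the newform of $E$. Choose a good inert prime $\fl$ with $p\nmid a_\fl$. By (H4), there is a Hecke operator $\sum c_\fa\rT_\fa$, with $c_\fa\in\Zp$, which acts as $1$ on $f$ and $\phi$ and kills all other eigenforms of the same weight and level, on $\mathrm{PGL}_2$ and on $B^\times/F^\times$. We may take every $\fa$ to be prime to $\fn\fc$ and to the discriminant of $K/F$. Multiplying by $a_\fl^{-1}\rT_\fl$, we may also take it to be divisible exactly once by $\fl$.

Write $x=x_1+x_2$ according to $B=K\oplus Kj$. Let $h_\fa=\prod h_v$ be the characteristic function of $\widehat F^\times\{x\in\cR_\fc:\Nm(x)\text{ generates }\fa\}$. We integrate $\sum_{\gamma\in B^\times/F^\times}h_\fa(a^{-1}\gamma a')$ against $\psi(a'/a)$, over two copies of $\cT(F)\backslash\cT(\widehat F)$. Elements of $K$ and of $Kj$ do not contribute, since their norms have even valuation at $\fl$. The other double cosets have trivial stabilisers. They are classified by $\alpha=\Nm(\gamma_1)/\Nm(\gamma)$, both locally and globally, and satisfy the Hasse principle. Hence
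\begin{equation}\label{eq:rtf}
\frac{\psi(\theta_\fc\theta_\fc^\iota)}{\langle\phi,\phi\rangle}=\sum_\fa c_\fa\sum_{0\ll\alpha\ll1}\ \prod_{v\nmid\infty}O_v(\alpha,\fa),\qquad O_v(\alpha,\fa)=\iint_{\cT(F_v)^2}h_v(x)\psi_v(x_1)\,da\,da'.
\end{equation}
Here $x=a^{-1}\gamma a'$ for a local element $\gamma$ with invariant $\alpha$, and $O_v=0$ if there is none. The inner product $\langle\phi,\phi\rangle$ lies in $\Zp$.

\emph{Step 2: twisting.} Let $\varepsilon$ be the quadratic character of $K/F$. Let $\pi(\psi)$ be the automorphic induction of $\psi$, and $I(\chi)=\chi\boxplus\chi^{-1}\varepsilon$. Both have weight one and central character $\varepsilon$. We define numbers $O_v^\chi(\alpha,\fa)$ with two properties.
\begin{enumerate}[(i)]
\item As a function of $\psi_1$, $O_v^\chi(\alpha,\fa)$ is an element of $\overline\ZZ_p[\Gamma_m^-]$. It is congruent to $O_v(\alpha,\fa)$ modulo the maximal ideal of $\overline\ZZ_p$.
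\item There is a vector in $\pi(\psi)_v\otimes I(\chi)_v$, fixed by the diagonal action of the level group $U_0(\fn)_v$, with Kirillov function $|y_1y_2|^{1/2}k_v(y_1,y_2)$, such that $O_v^\chi(\alpha,\fa)=k_v(\alpha u,(1-\alpha)u)$ when $u$ generates $\fa_v$. For almost all $v$ it is the normalised spherical vector.
\end{enumerate}
We use the fact that the characteristic function $\mathbf 1_v$ of $\cR_{\fc,v}$ is fixed by $\SL_2(F_v)\cap U_0(\fn)_v$ in the Weil representation of $B_v$. This holds in particular for $v\mid\fc$, where the order is maximal. The Weil representation of $B_v$ is the tensor product of those of $K_v$ and $K_vj$.

Suppose $v$ splits, and write $x=\stbt{x_{11}}{x_{12}}{x_{21}}{x_{22}}$, so that $\psi_v(x_1)=\psi_w(x_{11}/x_{22})$ for a prime $w\mid v$. Define $O_v^\chi$ by inserting $\chi_v(x_{12}/x_{21})$ into the integral. The integrand is invariant under $\cO_{\fc,v}^\times\times\cO_{\fc,v}^\times$, which gives (i). For a unitary character $\eta$ of $F_v^\times$, the map
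\[ \Phi\longmapsto|y|^{1/2}\int\Phi(a,y/a)\,\eta(a^2/y)\,d^\times a \]
from the Weil representation of the split plane to the Kirillov model of $\eta\boxplus\eta^{-1}$ is $\SL_2$-equivariant \cite[\S\S1, 3]{JL}. Apply it to $\mathbf 1_v$, with $\eta=\psi_w$ on the diagonal entries and $\eta=\chi_v$ on the off-diagonal entries. Then average over $\diag(\cO_v^\times,1)$. The resulting integral is over the same orbit as $O_v^\chi$, with a proportional Haar measure. This gives (ii).

Suppose $v$ is inert and $v\nmid\fn^-$. Then $O_v=1$ if $\alpha u$ and $(1-\alpha)u$ both have even non-negative valuation, and $O_v=0$ otherwise. This is the product of two spherical Kirillov functions of $I(1)_v=\pi(\psi)_v$. We define $O^\chi_v$ by replacing the second by the spherical function of $I(\chi)_v$. Both properties are clear.

Finally, suppose $v$ is ramified in $K$ or divides $\fn^-$. Then $\psi_v=1$, $\chi_v$ is unramified and $\fa_v=1$. The function $(g_1,g_2)\mapsto((g_1,g_2)\mathbf 1_v)(0)$ on $\SL_2\times\SL_2$ defines a Siegel--Weil section of $I(1)_v\otimes I(1)_v$. Its values on the maximal compact subgroup are $p$-integral. Its Whittaker integral at $(y_1,y_2)$ is a root of unity times the volume of $\{x\in\cR_v:\Nm x_i=y_i\}$. Average the section over $\diag(\cO_v^\times,1)$, which acts on it through a $2$-group. The resulting Kirillov function and $O_v$ are both constant multiples of the proportion of elements of unit norm and invariant $\alpha$ which lie in $\cR_v$. The constants are products of roots of unity and of powers of $2$, $q_v^{1/2}$ and $L(1,\varepsilon_v)$. They are $p$-adic units, because (H3) implies $p\nmid q_v^2-1$ for $v\mid\fn^-$. We rescale the section so that (ii) holds for $\chi=1$.

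Now take the section of $I(1)_v\otimes I(\chi)_v$ with the same restriction to the maximal compact subgroup, and define $O_v^\chi$ by (ii). Splitting the Whittaker integral into shells shows that it is a Laurent polynomial in $\chi_v(\varpi_v)$ with $p$-integral coefficients. This gives (i).

\emph{Step 3: conclusion.} Let $\psi_1$ be primitive, so that $\pi(\psi)$ is cuspidal. The tensor product of the vectors in (ii) is a finite sum $\sum\theta_i\otimes\mathcal E_i$, with $\theta_i\in\pi(\psi)$ and $\mathcal E_i\in I(\chi)$ holomorphic of weight one. So $G=\sum\theta_i\mathcal E_i$ is a cusp form of weight two, level $\fn$ and trivial character. Multiplying Fourier expansions, its $\fa$-th coefficient is $\sum_\alpha\prod_vO_v^\chi(\alpha,\fa)$. The constant terms of the $\mathcal E_i$ do not contribute, since $\fl$ divides $\fa$ exactly once. Thus the coefficient of $f$ in $G$ is $\psi_1(\beta)$, where
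\[ \beta=\sum_\fa c_\fa\sum_\alpha\prod_vO_v^\chi(\alpha,\fa)\in\overline\ZZ_p[\Gamma_m^-]. \]
By (i) and \eqref{eq:rtf}, $\langle\phi,\phi\rangle\beta$ is congruent to $\theta_\fc\theta_\fc^\iota$. By Lemma \ref{lem:mu}, $\beta$ is not killed by $\prod(\gamma_\fp^{p^{m-1}}-1)$. So $\psi_1(\beta)\ne0$ for some primitive $\psi_1$, and then $\langle\theta_i\mathcal E_i,f\rangle\ne0$ for some $i$. By the Rankin--Selberg method \cite{Jac72}, this inner product is a finite multiple of $L(E/K,\chi\psi,1)$. So that value is non-zero.
\end{proof}

\section{Upper bounds over CM fields}\label{s:K}

\subsection{Separating the characters}

\begin{proposition}\label{prop:sep}
Let $\xi=\chi\psi$ be dominant, with $\chi\neq1$ and $L(E/K,\xi_a,1)\ne0$ for all $a$. Suppose there is a good prime $\fr$ of $K$ at which $\xi$ is unramified and whose inertia group surjects onto the image of $\chi$. Then, in any family satisfying Lemma \ref{lem:W}(ii), we have $\bC(\xi)\mid\bL(\xi)$ in $\cO[[X]][1/p]$.
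\end{proposition}

\begin{proof}
Let $\tau_0$ be an inertia element at $\fr$ such that $\zeta=\chi(\tau_0)$ generates the image of $\chi$. Then $\psi(\tau_0)=\zeta^{-1}$, so
\[ \xi_a(\tau_0)=\zeta^{a-1},\qquad\xi_a^c(\tau_0)=\zeta^{a+1}. \]
Let $t$ be a regular point. Apply Proposition \ref{prop:anchor}, and let $\wp$ be a prime factor of $\widetilde\bC(\xi)$ vanishing at $t$. We must show that $\wp\mid\widetilde\bL(\xi)$.

Regular points are Zariski dense in the divisor of $\wp$. So Proposition \ref{prop:Z} shows that $\wp$ divides $\xi_a(\widetilde\bL_\Sigma)$ for some $a$. By Proposition \ref{prop:anchor}(b), $\wp$ vanishes at the origin $X=U=y=0$. By \eqref{eq:euler} and our hypotheses, the value of $\xi_a(\widetilde\bL_\Sigma)$ at the origin is a non-zero multiple of
\[ (\zeta^{a-1}-1)^{2k}(\zeta^{a+1}-1)^{2k}. \]
Hence $a=\pm1$. The Euler factors at $\Sigma$ are non-zero at the origin, so $\wp$ divides $\widetilde\bL(\xi_1)$ or $\widetilde\bL(\xi_{-1})$.

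These two elements differ by a unit of $\cO[[X,U,y]][1/p]$. Indeed, the elements $\rN_v$ in \eqref{eq:depl} are killed by $\xi_{\pm1}$ at its ramified primes, and tend to zero at the auxiliary primes. So $\widetilde\bL(\xi_{\pm1})$ is a non-zero constant times the limit of $\xi_{\pm1}\widetilde\Psi_N(\Theta_{\ff\widetilde Q_N})$, where $\ff$ is the conductor of $\xi_{\pm1}$. Now $\xi_{-1}\widetilde\Psi_N$ is the inverse of the conjugate of $\xi_1\widetilde\Psi_N$. The formula \eqref{eq:MT} is invariant under conjugation, and $\Theta_\fm^\iota\doteq\Theta_\fm$.
\end{proof}

\subsection{The equivariant bound}

\begin{theorem}\label{thm:K}
For every finite set $S$ of good split primes of $K$, we have $\cC_S\mid\cL_S$ in $\Lambda_S$.
\end{theorem}

\begin{proof}
Take the family of Lemma \ref{lem:W}. By \eqref{eq:glue}, it suffices to show that $\xi_0(\mathfrak J_S)=0$ for every character $\xi_0$ of $G_S$. Let $p^j$ be the order of $\xi_0$, and let $n>j$. Choose a neutral split prime $\fr$, with $\fr,\bar\fr\notin S$, such that $\bar\fr$ splits in $\cH_n$. Let $\lambda^0:G_K\to\ZZ/p^n$ be as in \eqref{eq:lambda}, ramified only at $\bar\fr$. Put $S'=S\cup\{\bar\fr\}$. Since $\fr$ is neutral, our family satisfies Lemma \ref{lem:W} for $S'$ too.

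Let $\eta$ be a character of order greater than $p^j$ which factors through $\lambda^0$. Consider $\xi=\xi_0\eta\psi_1=\chi\psi$, where $\psi_1$ is a character of $\Gamma^-$. The character $\chi$ does not depend on $\psi_1$. It has the same order as $\eta$, and so does its restriction to inertia at $\fr$, while $\xi$ is unramified at $\fr$. The $\psi_1$ for which $\xi$ is dominant are Zariski dense. By Proposition \ref{prop:NV}, applied once for each $a$, this remains true if we also require $L(E/K,\xi_a,1)\ne0$ for all $a$. For these $\psi_1$, Proposition \ref{prop:sep} and \eqref{eq:glue} give $\xi(\mathfrak J_{S'})=0$. By density, $\xi_0\eta(\mathfrak J_{S'})=0$.

An element of $\cO[\ZZ/p^n]$ which vanishes at all characters of order greater than $p^j$ is a multiple of the norm element of the subgroup of order $p^{n-j}$. So $\xi_0(\mathfrak J_{S'})\subset p^{n-j}\cO$. As $P_{\bar\fr}$ is a unit, it follows that $\xi_0(\bL_S)$ lies in the ideal $(\xi_0(\bC_S),p^{n-j})$. That is, $\xi_0(\mathfrak J_S)\subset p^{n-j}\cO$. We conclude by letting $n\to\infty$.
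\end{proof}

\section{Upper bounds over totally real fields}\label{s:F}

\subsection{Descent}

Let $S$ be a finite set of good primes of $F$ which split in an admissible field $K$. We push Theorem \ref{thm:K} forward to the group $G_S$ of $F$. The Selmer complex over $K$ splits as a direct sum by Shapiro's lemma, and the $L$-function factors by Proposition \ref{prop:L}. So
\begin{equation}\label{eq:prod}
\cC_S(E)\,\cC_S(E^K)\ \big|\ p^c\,\cL_S(E)\,\cL_S(E^K),
\end{equation}
where $c$ depends only on the three periods. The same relation therefore holds in any family over $F$ whose primes split in $K$.

Such primes have the same Euler factors for $E$ and $E^K$, so the argument of Proposition \ref{prop:sep} cannot tell these curves apart. We use two fields instead, and make their contributions coprime.

\begin{theorem}\label{thm:F}
For every finite set $S$ of good primes of $F$, we have $\cC_S\mid\cL_S$ in $\Lambda_S$.
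\end{theorem}

\begin{proof}
Take the family of Lemma \ref{lem:W}. By \eqref{eq:glue}, it suffices to prove that $\bC(\chi)\mid\bL(\chi)$ at each regular point $t$, for every character $\chi$ of $G_S$ of sign $s$. We may suppose $\bL(\chi)\ne0$.

The twist by $\chi$ of the automorphic representation of $E$ is not self-dual. By the theorem of Friedberg and Hoffstein \cite[Theorem A]{FH}, it has infinitely many quadratic twists with non-zero central value and prescribed behaviour at finitely many places. So there are distinct admissible fields $K_1,K_2$, split at $S$, with $L(E^{K_j},\chi,1)\ne0$. We omit $\chi$ from the notation, and use subscripts $0,1,2$ for $E,E^{K_1},E^{K_2}$. Then $\bL_0\bL_1\bL_2\ne0$.

Apply Proposition \ref{prop:anchor} to $E$. Let $\wp\in(V_i,y_i)$ be a prime factor of $\widetilde\bC_0$. We must show that $\wp\mid\widetilde\bL_0$.

\emph{Step 1: a point on $\wp$.} Let $\bC_j',\bL_j'$ belong to the family in which the new neutral primes have been added, but not the new Kolyvagin primes. Choose a point $t'$ with $y=0$, $U_i=0$ and $U_b\ne0$ for $b\ne i$. We take it general enough that the old variables and $\bL_0'\bL_1'\bL_2'$ are non-zero there. Then $\wp(t')=0$. By \eqref{eq:prod}, the $\bC_j'$ are non-zero at $t'$. The Euler factors at $w_b$, for $b\ne i$, are also non-zero. So, after inverting $p$, the three complexes at $t'$ are acyclic if we impose the unramified condition at $w_i$.

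With the relaxed condition at $w_i$, each therefore has a one-dimensional $H^1$, spanned by a class $z_j$. Consider also the Cartier dual of the representation for $E^{K_1}$, with the orthogonal conditions at $p$ and the same relaxed conditions. Its limit complex at $t'$ has Euler characteristic zero, and its $H^2$ surjects onto the local $H^2$ at $w_i$. So its $H^1$ contains a non-zero class $z_1^*$.

\emph{Step 2: one more prime.} Add a neutral prime and a Kolyvagin prime $w_0$, with variables $U_0$ and $y_0$, exactly as in the proof of Proposition \ref{prop:anchor}. Thus $x_{w_0}=V_0^2$. We keep the name $V_i$ for the square root of $x_{w_i}$ in the new family. Since $K_1\ne K_2$, Lemma \ref{lem:cheb} allows us to arrange that, in the limit,
\[ \ev_{w_0}(z_1)\ne0,\qquad\ev_{w_0}(z_1^*)\ne0,\qquad\ev_{w_0}(z_2)=0. \]
Write $\widehat\bC_j,\widehat\bL_j$ for the elements of this family. We work in its local ring at $t'$, which is regular. We claim that $\widehat\bC_1$ and $\widehat\bC_2$ are coprime there.

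Lemma \ref{lem:det} applies at $t'$ with $I=\{w_i,w_0\}$. Let $H_j$ be the two-dimensional $H^1$ at $t'$. Give $y_i,y_0$ weight $2$, and the other local coordinates, including $V_i$ and $V_0$, weight $1$. The initial form of $\widehat\bC_j$ is then, up to a scalar,
\[ (y_i\ev_{w_i}-V_i^2\partial_{w_i})\wedge(y_0\ev_{w_0}-V_0^2\partial_{w_0})\quad\text{on }\textstyle\bigwedge^2H_j. \]
This is a bilinear form in $(V_i^2,y_i)$ and $(V_0^2,y_0)$. It is non-zero, since $(\partial_{w_i},\partial_{w_0})$ is injective on $H_j$. If it is non-degenerate then it is irreducible as a polynomial, being linear in $y_0$ with coprime coefficients. Otherwise it is reducible. It is non-degenerate exactly when both localisations, at $w_i$ and at $w_0$, are injective on $H_j$.

For $j=2$, the class $z_2$ is locally trivial at $w_0$, so the form is degenerate. For $j=1$, a class which is locally trivial at $w_0$ is a multiple of $z_1$, and hence zero. A non-zero class which is locally trivial at $w_i$ must be ramified at $w_0$. Its pairing with $z_1^*$ is then non-zero at $w_0$ and zero at all other primes. This contradicts the reciprocity law modulo $\varpi^N$ for large $N$, since the local cohomology at the other relaxed primes has bounded exponent. So the form for $j=1$ is non-degenerate. Thus $\widehat\bC_1$ is irreducible, and $\widehat\bC_2$ has an initial form of the same weight which is not proportional to that of $\widehat\bC_1$. This proves the claim.

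\emph{Step 3: conclusion.} By \eqref{eq:prod}, we have $\widehat\bL_0\widehat\bL_j=h_j\widehat\bC_0\widehat\bC_j$ in the local ring, for $j=1,2$. Set all the $y$'s to zero and cancel the common Euler factors. Since $\bL_0'\bL_j'$ is non-zero at $t'$, we see that $h_j$ is a unit. So $\widehat\bL_0$ divides both $\widehat\bC_0\widehat\bC_1$ and $\widehat\bC_0\widehat\bC_2$, and hence it divides $\widehat\bC_0$. The quotient is a unit by the same argument, since $\bC_0'(t')\ne0$.

Now set $y_0=0$, cancel the Euler factor at $w_0$, and set $U_0=0$. We obtain $\widetilde\bL_0\doteq\widetilde\bC_0$ in the local ring at $t'$. As $\wp$ vanishes at $t'$, it divides $\widetilde\bL_0$.
\end{proof}

\subsection{Proofs of the main theorems}

Theorem \ref{B} consists of Theorems \ref{thm:K} and \ref{thm:F}.

\begin{proof}[Proof of Theorem \ref{A}]
Project Theorem \ref{thm:F}, for $S=\varnothing$, to $\Lambda$. By (S3), $X^s(E/F_\infty)$ is the cokernel of a square matrix whose determinant divides $L_p^s(E)$.
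\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
After inverting $p$, the specialisation of $H^s_w$ at $\chi$ is the Bloch--Kato subspace. For $\chi=1$ this was noted in \S\ref{s:Sel}. Otherwise Lemma \ref{lem:loc} gives an inclusion, and the dimensions agree. So $H^1_{\mathrm f}(F,V_pE\otimes\chi)$ is the kernel of the above matrix at $\chi$. Its dimension is at most the order of vanishing of the determinant, and hence at most $\ord_\chi L_p^s(E)$. The next two assertions follow from this and Proposition \ref{prop:L}.

If both $L_p^\pm(E)$ are non-zero, they have finitely many zeros. So the rank of $E$ is bounded in the layers of $F_\infty$. The torsion subgroup of $E(F_\infty)$ is finite by Serre's open image theorem, and it follows in the usual way that $E(F_\infty)$ is finitely generated.
\end{proof}

\end{document}
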